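\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prop}[lma]{Proposition}
\newtheorem{df}[lma]{Definition}
\newtheorem{rem}[lma]{Remark}
\newtheorem{notn}[lma]{Notation}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\JS}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

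\title[Amenable quantum symmetries]{Equivariant $\mathcal{Z}$-stability for amenable quantum symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every action of an amenable unitary tensor category on a separable, simple, unital,
nuclear, $\JS$-stable C*-algebra is equivariantly $\JS$-stable. The same holds for outer amenable
actions of arbitrary unitary tensor categories. There is no condition on the traces. This carries
the recent theorems of OpenAI and Gardella from discrete groups to quantum symmetries. It follows
that finite index inclusions with amenable standard invariant split off $\JS$, and that an action
of a compact group on a unital nuclear C*-algebra, with simple crossed product, is equivariantly
$\JS$-stable exactly when its fixed point algebra is $\JS$-stable.

The main step is a direct construction of invariant central matrix algebras in the uniform tracial
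ultrapower, valid without simplicity or nuclearity. We compress a large central matrix algebra to
obtain many small, almost invariant pieces, and multiply two commuting families of such pieces along
the edges of a random bipartite graph. No Gaussian variables, local-to-global principles or
classification theorems for actions on von Neumann algebras are needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The classification of symmetries of an operator algebra usually begins by finding central sequences
that the symmetry does not move. For amenable groups acting on the hyperfinite $\mathrm{II}_1$
factor $\mathcal R$, this is part of Ocneanu's theorem \cite{Ocneanu}. Jones' index theory then
showed that automorphisms account for only some of the symmetries of $\mathcal R$. The others are
bimodules of finite index, and these form unitary tensor categories. Invariant central sequences
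are equally important there: see the work of Bisch \cite{Bisch} and Popa \cite{Popa} on
subfactors, and that of Masuda--Tomatsu \cite{MT} on minimal actions of compact groups.

For simple nuclear C*-algebras, the role of $\mathcal R$ is taken by the Jiang--Su algebra $\JS$.
Szab\'o conjectured in \cite{SzSI} that actions of amenable groups on simple nuclear $\JS$-stable
algebras always absorb the trivial action on $\JS$. His equivariant version of property (SI) of
Matui--Sato \cite{MS} reduces this to a problem about traces, which Szab\'o--Wouters
\cite{SWMcDuff,SWGamma} reduced further to equivariant property Gamma. In the unital case, that
problem was solved by OpenAI \cite{OAI} with Gaussian quadratic forms, and Gardella \cite{Gar}
extended the solution to amenable actions of all countable groups.

Much less is known beyond groups. Evington, Gir\'on Pacheco and Jones \cite{EGJ} defined
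equivariant $\JS$-stability for actions of unitary tensor categories, characterized it by central
sequences, and verified it for a class of actions on AF-algebras. The proofs in \cite{OAI,Gar} do
not apply in this setting. They are built on the translates $\alpha_g(x)$ of a central sequence
$x$, and a bimodule which is not invertible induces no homomorphism of the central sequence algebra.
They also use the absorption theorem for group actions on von Neumann algebras from \cite{SWMcDuff}.

In this paper we prove that equivariant $\JS$-stability is nevertheless automatic. All our
categories have countably many simple objects, and an action is \emph{outer} if it is fully
faithful. Amenability of an action is defined in Definition~\ref{df:amenable}.

\begin{thmintro}\label{thmA}
Let $A$ be a separable, simple, unital, nuclear, $\JS$-stable C*-algebra, and let a unitary tensor
category $\cC$ act on $A$. Suppose that $\cC$ is amenable, or that the action is outer and amenable.
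Then the action is equivariantly $\JS$-stable.
\end{thmintro}

Amenable categories include fusion categories, representation categories of compact groups and of
coamenable compact quantum groups of Kac type, and the pointed categories that describe anomalous
actions of amenable groups. Theorem~\ref{thmA} also recovers the main theorem of \cite{Gar}; see
Remark~\ref{rem:groups}. Some amenability is needed already for groups \cite{GL}.

The tracial part of the argument holds much more generally. We write $(A^\omega)^{\cC}$ for the
algebra of invariant central sequences in the uniform tracial ultrapower.

\begin{thmintro}\label{thmB}
Let $A$ be a separable, unital, $\JS$-stable C*-algebra with $T(A)\ne\emptyset$, and let a unitary
tensor category $\cC$ act amenably on $A$. Then for every $d\ge2$ there is a unital homomorphism
$M_d\to(A^\omega)^{\cC}$.
\end{thmintro}

Our first application concerns inclusions. It covers crossed products by amenable discrete quantum
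groups of Kac type, as well as inclusions of finite index.

\begin{corintro}\label{corC}
Let $A$ and $\cC$ be as in Theorem~\ref{thmA}. Let $A\subseteq B$ be a unital inclusion such that
$B$ is generated by the ranges of countably many bounded $A$-bimodule maps $X\to B$, with
$X\in\cC$. Then there is an isomorphism $B\cong B\otimes\JS$ carrying $A$ onto $A\otimes\JS$, and
every intermediate C*-algebra is $\JS$-stable. This applies whenever $A\subseteq B$ has finite
Watatani index and the $A$-bimodule $B$ generates an amenable category.
\end{corintro}

The second application is to compact groups. Here $\JS$-stability of the algebra does not suffice:
the dual action of $\mathbb T^2$ on an irrational rotation algebra has the compact operators as
its crossed product. The correct condition is on the fixed points.

\begin{corintro}\label{corD}
Let $\alpha$ be an action of a compact metrizable group $G$ on a separable, unital, nuclear
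C*-algebra $B$, and suppose that $B\rtimes_\alpha G$ is simple. Then $\alpha$ is cocycle conjugate
to $\alpha\otimes\id_{\JS}$ if and only if $B^\alpha$ is $\JS$-stable.
\end{corintro}

We do not know whether simplicity and nuclearity can be removed from Theorem~\ref{thmA}, and our
methods do not reach noncompact connected groups such as $\mathbb R$.

\subsection{Sparse products and equivariant absorption}

Amenability provides a unital completely positive map $\Phi$ on central sequences whose range is
almost invariant. For a group it is a F\o lner average. It is far from multiplicative, but it is
the compression of a homomorphism on a module of finite rank. Take a central copy of $M_k$, with
$k$ much larger than this rank. On most corners $M_2\subseteq M_k$, the map $\Phi$ is then nearly
of order zero; this is a finite dimensional form of Popa's local quantization \cite{Popa}.
Cutting the spectrum at a random level, as in \cite{Connes}, gives approximate copies of $M_2$.
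They have trace of order $1/k$, and on average they are almost invariant relative to their size.

These pieces have to be assembled into something whose size does not tend to zero. The difficulty
is that they are good only on average, and which of them are good depends on the trace. We take
two commuting families $(y_s)$ and $(y'_s)$, each with $L$ members, and form
\[
 \sum_{(s,s')\in\cE}y_s\,y'_{s'}
\]
for a fixed set $\cE$ of pairs. Under an extreme trace, the relevant moments of this sum are
bilinear in data from the two families. These data are convex combinations of only
$e^{O(L\log L)}$ extreme cases, whereas $\cE$ is determined by $L^2$ independent choices. Hence a
single random $\cE$ samples the pairs correctly for all traces at once. This is the counting
behind the two-source extractors of Chor--Goldreich \cite{CG}. The sum is nearly a projection of
trace independent of $k$ and $\Phi$, and it carries an almost invariant copy of $M_2$.

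\section{Preliminaries}

We fix a free ultrafilter $\omega$ and a separable unital C*-algebra $A$. A \emph{trace} is a
bounded positive tracial functional. For a trace $\theta$, the norms $\|\cdot\|_1$ and
$\|\cdot\|_2$ are those of its GNS von Neumann algebra, and $d_\theta(a)$ is the trace of the
support of $a\ge0$.

\subsection{Ultrapowers and bimodules}

We denote the norm ultrapower by $A_\omega$. If $T(A)\ne\emptyset$, let $J\subseteq A_\omega$ be
the ideal of sequences with $\lim_{n\to\omega}\sup_{\tau\in T(A)}\tau(a_n^*a_n)=0$, and set
$A^\omega=A_\omega/J$. Sequences in $T(A)$ define the \emph{limit traces}. The map
$A_\omega\cap A'\to A^\omega\cap A'$ is surjective \cite[Section 4]{KR}. If $A$ is $\JS$-stable,
then $A^\omega\cap A'$ contains every matrix algebra unitally. We will use Kirchberg's
$\varepsilon$-test \cite[Lemma 3.1]{KR}: countably many conditions on a bounded sequence, each
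given by an ultralimit, can be met exactly if every finite set of them can be met approximately.

A \emph{bimodule} is a finitely generated projective right Hilbert $A$-module $X$ with a unital
left action $\lambda\colon A\to\cL(X)$. It has a finite frame $\xi_1,\dots,\xi_{r}$, and we fix
one and write $r=r_X$. The module $X_\omega=X\otimes_AA_\omega$ is the ultrapower of $X$, so
$\lambda$ extends coordinatewise to $A_\omega$. For $\tau\in T(A)$, the functional
$a\mapsto\sum_i\tau(\ip{\xi_i}{a\xi_i})$ is a trace of norm at most $r_X$. Therefore $\lambda$
descends to an action of $A^\omega$ on $X^\omega=X\otimes_AA^\omega$. A tracial state $\tau$ on
$A^\omega$ induces a trace
\[
 \Tr_\tau(T)=\sum_{i}\tau(\ip{\xi_i}{T\xi_i})
\]
on $\cL(X^\omega)$, of norm at most $r_X$.

\begin{notn}
Let $x\in A_\omega\cap A'$. We write $\rho(x)=1_X\otimes x$ for the operator on $X_\omega$ given
by $\xi\otimes a\mapsto\xi\otimes xa$. For a second bimodule $Y$, we write
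$m(x)=1_Y\otimes\lambda(x)$ for the operator on $(Y\otimes X)_\omega=Y\otimes_AX_\omega$ that
inserts $x$ between the factors. Both $\rho$ and $m$ are unital homomorphisms whose ranges commute
with $\lambda(A)$. The same notation is used over $A^\omega$, where
\begin{equation}\label{eq:rho}
 \Tr_\tau(\rho(x))\le r_X\,\tau(x)\qquad\text{for all }x\in(A^\omega\cap A')_+.
\end{equation}
\end{notn}

\subsection{Actions and absorption}

We refer to \cite{NT} for unitary tensor categories. We write $\Irr(\cC)$ for a set of
representatives of the simple objects, $d_X$ for the dimension of $X$, and
$R_X\colon\mathbf 1\to\bar X\otimes X$ and $\bar R_X\colon\mathbf 1\to X\otimes\bar X$ for
standard solutions of the conjugate equations, so that $R_X^*R_X=\bar R_X^*\bar R_X=d_X$. An
\emph{action} of $\cC$ on $A$ is a unitary tensor functor from $\cC$ to bimodules. We omit the
functor from the notation.

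\begin{df}
An element $x\in A_\omega\cap A'$ is \emph{invariant} if $x\xi=\xi x$ for all $X\in\cC$ and
$\xi\in X$. Equivalently, $\lambda(x)=\rho(x)$ on every $X_\omega$. The invariant elements form a
C*-algebra $(A_\omega)^{\cC}$, and $(A^\omega)^{\cC}\subseteq A^\omega\cap A'$ is defined in the
same way.
\end{df}

Note that
\begin{equation}\label{eq:invm}
 m(x)=\lambda(x)\quad\text{on }(Y\otimes X)_\omega\text{, if $x$ is invariant and }X,Y\in\cC,
\end{equation}
and likewise over $A^\omega$. The action is \emph{equivariantly $\JS$-stable} if it is cocycle
conjugate to the induced action on $A\otimes\JS$.

\begin{thm}[\cite{EGJ}]\label{thm:EGJ}
An action of $\cC$ on a separable unital C*-algebra $A$ is equivariantly $\JS$-stable if and only
if there is a unital homomorphism $\JS\to(A_\omega)^{\cC}$.
\end{thm}

\subsection{Amenability}

For a finite set $K\subseteq\Irr(\cC)$, set $\cH_K=\bigoplus_{X\in K}\bar X\otimes X$, and let
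$\cH$ be the union of these bimodules. Every computation with $\cH$ below involves only finitely
many summands. On $\cH$, on $U\otimes\cH$ and on $\cH\otimes U$, the operator $m(x)$ always
inserts $x$ between $\bar X$ and $X$.

We recall the regular half-braiding of \cite{LR,NY}. Fix $U\in\cC$. For $X,Y\in\Irr(\cC)$, let $t$
run through an orthonormal basis of isometries $Y\to X\otimes U$, and set
\[
 t^\flat=\Bigl(\frac{d_X}{d_Y}\Bigr)^{1/2}(1_{\bar X}\otimes\bar R_Y^*)
 (1_{\bar X}\otimes t^*\otimes1_{\bar Y})(R_X\otimes1_{U\otimes\bar Y})
 \colon U\otimes\bar Y\to\bar X.
\]
By Frobenius reciprocity, the $t^{\flat*}$ form an orthonormal basis of isometries
$\bar X\to U\otimes\bar Y$. Hence
\[
 c_U=\sum_{X,Y,t}t^\flat\otimes t\colon U\otimes\cH\to\cH\otimes U
\]
is unitary. It intertwines the operators $m(x)$, because $t^\flat$ acts to the left of the
insertion and $t$ is a bimodule map acting to its right. The conjugate equations give
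\begin{equation}\label{eq:cap}
 (R_X^*\otimes1_U)(t^\flat\otimes t)
 =\Bigl(\frac{d_Y}{d_X}\Bigr)^{1/2}(1_U\otimes R_Y^*)(t^{\flat*}t^\flat\otimes1_Y).
\end{equation}
Summing over $X$ and $t$, we see that the (generally unbounded) bimodule map
$\Omega=\sum_Xd_X^{1/2}R_X^*\colon\cH\to A$ satisfies
\begin{equation}\label{eq:Omega}
 (\Omega\otimes1_U)\,c_U=1_U\otimes\Omega.
\end{equation}

Let $\zeta\in(\cH_K)_\omega$ commute with $A$ and satisfy $\ip\zeta\zeta=1$. Then
\[
 V=\zeta\otimes1_U\qquad\text{and}\qquad W=c_U(1_U\otimes\zeta)
\]
are isometries $U_\omega\to(\cH\otimes U)_\omega$ which commute with the left action of $A$. The
formula $\Phi(x)=\ip{\zeta}{m(x)\zeta}$ defines a unital completely positive map of
$A_\omega\cap A'$ to itself, and on $U_\omega$ we have
\begin{equation}\label{eq:VW}
 \lambda(\Phi(x))=V^*m(x)V\qquad\text{and}\qquad\rho(\Phi(x))=W^*m(x)W.
\end{equation}

\begin{df}\label{df:amenable}
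We call $\zeta$ a \emph{$(K,U,\varepsilon)$-vector} if $\|V-W\|\le\varepsilon$. The action is
\emph{amenable} if for all $U\in\cC$ and $\varepsilon>0$ there is a $(K,U,\varepsilon)$-vector for
some finite $K$.
\end{df}

This is modelled on the quasi-central approximation property; see \cite{OS}. Let $\Gamma_U$ be the
operator on $\ell^2(\Irr(\cC))$ whose $(Y,X)$ entry is the multiplicity of $Y$ in $X\otimes U$.
One always has $\|\Gamma_U\|\le d_U$, and $\cC$ is \emph{amenable} if equality holds for all $U$.
For self-conjugate $U$, one has $\|\Gamma_U\|=\lim_n(\dim\mathrm{End}(U^{\otimes n}))^{1/2n}$; see
\cite{HI} and \cite[Section 2.7]{NT}.

\begin{lma}\label{lem:amen}
Let an amenable category $\cC$ act on $A$.
\begin{enumerate}[(a)]
\item The action is amenable.
\item If $A$ is simple, let $\cD$ be the full category of direct summands of the bimodules
$X\in\cC$. Then the tautological action of $\cD$ on $A$ is outer and amenable, and
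$(A_\omega)^{\cD}=(A_\omega)^{\cC}$.
\end{enumerate}
\end{lma}
\begin{proof}
(a) Let $f\in\ell^2(\Irr(\cC))$ be a nonnegative unit vector with finite support, and set
$\zeta=\sum_Xf(X)d_X^{-1/2}R_X(1)$. If $U$ is simple, then the partial trace over $\bar Y$ of the
projection $t^{\flat*}t^\flat$ is $d_X/d_U$. So \eqref{eq:cap} shows that $V^*W$ is the scalar
$\ip{\Gamma_Uf}{f}/d_U$. Given an arbitrary $U$, choose a self-conjugate $U'$ containing it, and
choose $f$ with $\ip{\Gamma_{U'}f}{f}$ close to $d_{U'}$. Then $\ip{\Gamma_{U_0}f}{f}$ is close to
$d_{U_0}$ for every simple summand $U_0$ of $U'$. As $V$ and $W$ respect direct sum decompositions
of $U$, it follows that $\|V-W\|$ is small.

(b) Since $A$ has trivial center, $\cD$ is a unitary tensor category. The functor $\cC\to\cD$ is
injective on morphisms and does not increase dimensions. For self-conjugate $U'\in\cC$, we get
\[
 \|\Gamma^{\cD}_{U'}\|\ge\|\Gamma^{\cC}_{U'}\|=d^{\cC}_{U'}\ge d^{\cD}_{U'}.
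\]
Every object of $\cD$ is contained in such a $U'$, so the proof of (a) applies to $\cD$. The other
assertions are clear.
\end{proof}

\begin{rem}\label{rem:groups}
Let $\alpha$ be an amenable action of a countable group $G$ on a simple $A$, and let $G_0$ be the
subgroup acting by inner automorphisms. By \cite{OS}, there is an equivariant unital completely
positive map from a commutative amenable $G$-algebra to $A_\omega\cap A'$. The averaging argument
of \cite[Lemma 3.1]{Gar} works equally well in norm, and gives commuting amenability weights
$(d_g)_{g\in G}$ in $A_\omega\cap A'$. The full category generated by $\alpha$ has simple objects
$G/G_0$, and $\cH=C_c(G/G_0,A)$. The vectors $\zeta(gG_0)=(\sum_{h\in gG_0}d_h)^{1/2}$ verify
Definition~\ref{df:amenable}. Thus Theorem~\ref{thmA} applies to $\alpha$.
\end{rem}

\subsection{Two facts about traces}

The first lets us control the extensions of most extreme components of a trace on a corner.

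\begin{lma}\label{lem:corner}
Let $\fB$ be a separable unital C*-algebra, let $q\in\fB$ be a projection, and set $B=q\fB q$.
There is a Borel function $D$ from the traces on $B$ to $[0,\infty]$ with the following properties.
\begin{enumerate}[(a)]
\item If $D(\theta)<\infty$, then $\theta$ extends to a trace on $\fB$ of norm $D(\theta)$.
\item If $\sigma$ is a trace on $\fB$, and $\mu$ is a measure on $T(B)$ with
$\int\theta\,d\mu(\theta)\le\sigma|_B$, then $\mu(\{D>M\})\le\|\sigma\|/M$ for all $M>0$.
\end{enumerate}
\end{lma}
\begin{proof}
By \cite[Lemma 2.3]{Brown}, there are $x_i\in\fB q$ such that the partial sums of
$\sum_ix_ix_i^*$ form an approximate unit for the ideal generated by $q$. Set
$D(\theta)=\sum_i\theta(x_i^*x_i)$. If this is finite, then $b\mapsto\sum_i\theta(x_i^*bx_i)$
extends $\theta$. It is tracial, since its values at $b^*b$ and $bb^*$ both equal
$\sum_{i,j}\|x_j^*bx_i\|_2^2$. In (b) we have
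$\int D\,d\mu\le\sum_i\sigma(x_ix_i^*)\le\|\sigma\|$, and Markov's inequality applies.
\end{proof}

The second allows us to use approximate relations on a projection of very small trace.

\begin{lma}\label{lem:relations}
Let $\cU$ be a C*-algebra, let $a$ lie in the closed ideal generated by $r_1,\dots,r_l\in\cU$,
and let $\delta>0$. There is $C_0>0$ with the following property. If $\pi$ is a homomorphism from
$\cU$ to a von Neumann algebra with a trace $\theta$, and $P$ is a projection acting as a unit on
$\pi(\cU)$, then
\[
 \|\pi(a)\|_1\le\delta\,\theta(P)+C_0\sum_{j}\|\pi(r_j)\|_1.
\]
\end{lma}
\begin{proof}
Approximate $a$ within $\delta$ by an element $a'$ of the algebraic ideal generated by the $r_j$,
and use $\|\pi(a-a')\|_1\le\delta\,\theta(P)$.
\end{proof}

\section{Small matrix algebras from compressions}\label{sec:small}

In this section and the next, $A$ and $\cC$ satisfy the assumptions of Theorem~\ref{thmB}, and we
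work over $A^\omega$. Our aim here is to construct the small pieces described in the introduction.

\subsection{Commuting copies}

Fix $K$, $U$ and $\varepsilon$ for which there is a $(K,U,\varepsilon)$-vector, and set
$N=1+r_{\cH_K}$. A \emph{datum of size $k$} consists of a $(K,U,\varepsilon)$-vector $\zeta$ and a
unital copy of $M_k$ in $A^\omega\cap A'$. We associate three separable unital algebras with it.

Regard $\zeta$ as a partial isometry on $A^\omega\oplus\cH_K^\omega$, whose initial projection $q$
is the projection onto the first summand. Let $m(M_k)$ act on the second summand, and set
\[
 \fB=C^*(\zeta,m(M_k))\qquad\text{and}\qquad B=q\fB q\subseteq A^\omega\cap A'.
\]
Thus $\Phi(x)=\zeta^*m(x)\zeta\in B$ for $x\in M_k$. Finally, let $C\subseteq\cL(U^\omega)$ be
generated by $\lambda(B)$, $\rho(B)$ and $V^*m(M_k)W$. It commutes with $\lambda(A)$.

Let $D$ be given by Lemma~\ref{lem:corner}. A trace $\tau$ on $A^\omega$ induces a trace on $\fB$
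that extends $\tau|_B$ and has norm at most $N\|\tau\|$. Hence, for a measure $\mu$ on $T(B)$,
\begin{equation}\label{eq:bad}
 \int\theta\,d\mu(\theta)\le\tau|_B\quad\Longrightarrow\quad\mu(\{D>M\})\le\frac{N\|\tau\|}{M}.
\end{equation}

\begin{lma}\label{lem:reindex}
\begin{enumerate}[(a)]
\item For every separable $S\subseteq A_\omega$, some $(K,U,\varepsilon)$-vector commutes with $S$.
\item For every separable $S\subseteq A^\omega$ and every $k$, there is a datum of size $k$ such
that $B$ commutes with $S$ and $C$ commutes with $\lambda(S)$.
\end{enumerate}
\end{lma}
\begin{proof}
We prove (b); the proof of (a) is the same. Represent an arbitrary datum by a sequence. Being a
datum amounts to countably many conditions on ultralimits. Choose countable dense sets of
polynomials in the generators of $B$ and of $C$; these commute with $A$ and $\lambda(A)$,
respectively. Let $(s_{j,n})_n$, for $j\in\mathbb N$, represent a dense sequence in $S$. Given
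$n$, all indices $l$ in some member of $\omega$ have the following properties: the $l$th
coordinate of the datum satisfies the first $n$ conditions within $1/n$, and the first $n$
polynomials in this coordinate commute with $s_{1,n},\dots,s_{n,n}$ within $1/n$ in the uniform
$2$-norm. Choose such an index $l(n)$, and reindex the datum along $n\mapsto l(n)$.
\end{proof}

It is essential that $K$, and hence $N$, does not depend on $S$ or $k$.

\subsection{The small pieces}

Let $q_0=1\in M_2$, and let $q_1,q_2,q_3\in M_2$ be the projections onto three real lines at
mutual angles $\pi/3$. Then
\begin{equation}\label{eq:trine}
 q_1+q_2+q_3=\tfrac32q_0.
\end{equation}
Conversely, suppose that nonzero projections satisfy \eqref{eq:trine}. Then the symmetries
$2q_i-q_0$ add up to zero, so the anticommutator of any two of them is $-q_0$, and they generate a
copy of $M_2$ as above. So $M_2$ is detected by one linear relation between projections.

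\begin{notn}
Let $n,\ell\ge1$, and let $k>n$ be an odd prime. For $a=1,\dots,n$ and $b\in\mathbb Z/k$, let
$e_{a,b}\in M_k$ be the projection onto the vector
$u_{a,b}=k^{-1/2}\bigl(e^{2\pi i(aj^2+bj)/k}\bigr)_{j\in\mathbb Z/k}$. For each $a$ these vectors
form an orthonormal basis, and $|\ip{u_{a,b}}{u_{a',b'}}|^2=1/k$ when $a\ne a'$, by the evaluation
of Gauss sums. For $c=1,\dots,n$, let $\iota_{a,b,c}\colon M_2\to M_k$ be the embedding given by
the pair $u_{a,b},u_{a,b+c}$. For $t=0,\dots,\ell-1$, set $f_t(x)=\min\{1,(\ell x-t)_+\}$.

A \emph{label} is a tuple $s=(a,b,c,t)$. There are $L=n^2\ell k$ labels, and $\E$ denotes the
average over them. Given a datum of size $k$, set
\[
 \varphi_s=\Phi\circ\iota_{a,b,c}\colon M_2\to B
 \qquad\text{and}\qquad y_{s,i}=f_t(\varphi_s(q_i))\quad(i=0,1,2,3).
\]
\end{notn}

The average of the $f_t$ is the identity function on $[0,1]$, and $\E\,\iota_{a,b,c}(1)=2/k$.
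Therefore the positive contractions $y_{s,i}$ satisfy
\begin{equation}\label{eq:avg}
 \E\,y_{s,0}=\frac2k\qquad\text{and}\qquad\E\,y_{s,i}\le\frac2k.
\end{equation}

\begin{prop}\label{prop:pieces}
Let $M\ge1$ and $0<\beta<1$. There are $n$ and $\ell$, depending only on $M$ and $\beta$, such
that the following hold for every odd prime $k>n$, every datum of size $k$, and $i=0,1,2,3$.
\begin{enumerate}[(a)]
\item If $\theta\in T(B)$ and $D(\theta)\le M$, then $d_\theta(y_{s,i})\le2M/k$ for all $s$, and
\[
 \E\bigl(d_\theta(y_{s,i})-\theta(y_{s,i})\bigr)\le\frac{2\beta}k,\qquad
 \E\,\bigl\|y_{s,1}+y_{s,2}+y_{s,3}-\tfrac32y_{s,0}\bigr\|_1\le\frac{2\beta}k.
\]
\item If $\theta\in T(C)$ and $D(\theta\circ\lambda),D(\theta\circ\rho)\le M$, then
\[
 \E\,\|\lambda(y_{s,i})-\rho(y_{s,i})\|_1\le\frac{7\varepsilon^{1/4}}k.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\ell\ge M/\beta$. We will choose $n$ below.

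(a) Extend $\theta$ to a trace $\sigma$ on $\fB$ of norm at most $M$, and set
$p_s=m(\iota_{a,b,c}(1))$. Since $M_k$ has a unique tracial state, we have
\begin{equation}\label{eq:rank}
 d_\theta(\varphi_s(1))=d_\sigma(\zeta^*p_s\zeta)\le\sigma(p_s)\le\frac{2M}k.
\end{equation}
This bounds $d_\theta(y_{s,i})$. For each $x$ there is at most one $t$ with $0<f_t(x)<1$. So the
average over $t$ of $d_\theta(y_{s,i})-\theta(y_{s,i})$ is at most $2M/(k\ell)\le2\beta/k$.

We next show that $\varphi_s$ is nearly of order zero, on average. Identify the corner
$(1-q)\fB(1-q)$ with $M_k\otimes\fB_0$ by means of $m$. Set $Q=\zeta\zeta^*$ and
$Q_0=1\otimes(\mathrm{tr}\otimes\id)(Q)$, and let $Q_1=Q-Q_0$. Then $Q_0$ commutes with $M_k$, and
$\|Q_1\|_2^2\le\sigma(Q)=1$. The maps $P_a(x)=\sum_be_{a,b}xe_{a,b}$ are orthogonal projections
on $L^2(\sigma)$, and $P_aP_{a'}=\mathrm{tr}\otimes\id$ for $a\ne a'$. Hence the vectors
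$P_a(Q_1)$ are pairwise orthogonal, and Bessel's inequality gives
\[
 \sum_{a,b}\|e_{a,b}Q_1e_{a,b}\|_2^2=\sum_a\|P_a(Q_1)\|_2^2\le1.
\]
For each fixed $a$ we also have $\sum_{b,c}\|e_{a,b}Q_1e_{a,b+c}\|_2^2\le1$. Thus each of the four
blocks of $p_sQ_1p_s$ has mean square $2$-norm at most $1/(nk)$, and
$\E\|p_sQ_1p_s\|_2^2\le4/(nk)$.

For matrix units $x,x'\in M_2$, the element $\varphi_s(x)\varphi_s(x')$ differs from
$\zeta^*Q_0\,m(\iota_{a,b,c}(xx'))\zeta$ by at most $\|p_sQ_1p_s\|_2$ in $2$-norm, and so does
$\varphi_s(1)\varphi_s(xx')$. By \eqref{eq:rank} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:oz}
 \E\,\|\varphi_s(x)\varphi_s(x')-\varphi_s(1)\varphi_s(xx')\|_1
 \le\Bigl(\frac{16}{nk}\cdot\frac{2M}k\Bigr)^{1/2}=\frac1k\Bigl(\frac{32M}n\Bigr)^{1/2}.
\end{equation}

Let $\cU$ be the universal C*-algebra generated by the range of a completely positive contraction
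$\varphi$ on $M_2$. Modulo the sixteen elements $\varphi(x)\varphi(x')-\varphi(1)\varphi(xx')$,
the map $\varphi$ has order zero. By the structure theorem of \cite{WZ}, it then has the form
$h\pi(\cdot)$ for a homomorphism $\pi$ commuting with $h$, so $f_t(\varphi(q_i))=f_t(h)\pi(q_i)$.
By \eqref{eq:trine}, the elements
\[
 f_t(\varphi(q_1))+f_t(\varphi(q_2))+f_t(\varphi(q_3))-\tfrac32f_t(\varphi(q_0))
 \qquad(0\le t<\ell)
\]
lie in the ideal generated by these sixteen elements. Apply Lemma~\ref{lem:relations} to them with
$\delta=\beta/(2M)$, taking for $P$ the support of $\varphi_s(1)$. The resulting constant $C_0$
depends only on $M$ and $\beta$. By \eqref{eq:rank} and \eqref{eq:oz}, the last estimate in (a)
holds as soon as $16C_0(32M/n)^{1/2}\le\beta$.

(b) Set $p=m(\iota_{a,b,c}(q_i))$, $h=\lambda(\varphi_s(q_i))$ and $h'=\rho(\varphi_s(q_i))$.
By \eqref{eq:VW},
\[
 h-h'=(V-W)^*pV+W^*p(V-W).
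\]
The inner products of $pV$ and $pW$ belong to $C$, so Cauchy--Schwarz gives
\[
 \|h-h'\|_1\le\theta\bigl((V-W)^*p(V-W)\bigr)^{1/2}\bigl(\theta(h)^{1/2}+\theta(h')^{1/2}\bigr).
\]
Since $\E p\le2/k$ and $\|V-W\|\le\varepsilon$, we obtain $\E\|h-h'\|_1\le4\varepsilon/k$.

We now use Connes' joint distribution argument \cite{Connes}. Let $\nu$ be the probability measure
on $[0,1]^2$ with $\theta(f(h)g(h'))=\int f(x)g(y)\,d\nu$. The $f_t$ are increasing, take values in
$[0,1]$, and average to the identity. Hence
\begin{align*}
 \frac1\ell\sum_t\|f_t(h)-f_t(h')\|_2^2\le\int|x-y|\,d\nu
 &\le\|h^{1/2}-h'^{1/2}\|_2\,\|h^{1/2}+h'^{1/2}\|_2\\
 &\le\|h-h'\|_1^{1/2}\bigl(2\theta(h+h')\bigr)^{1/2},
\end{align*}
where the last step is the Powers--St\o rmer inequality. Averaging gives
\[
 \E\,\|\lambda(y_{s,i})-\rho(y_{s,i})\|_2^2\le(4\varepsilon/k)^{1/2}(8/k)^{1/2}
 \le6\sqrt\varepsilon/k.
\]
By (a) and \eqref{eq:avg}, the support of $\lambda(y_{s,i})-\rho(y_{s,i})$ has average trace at
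most $8/k$. One more application of Cauchy--Schwarz proves (b).
\end{proof}

\section{Sparse products and invariant matrix algebras}

We now assemble the pieces. Proposition~\ref{prop:pieces} leaves us with errors that are small
only on average over the labels, and the following combinatorial fact allows us to use such
averages uniformly. It is proved in Appendix~\ref{app}. For a matrix $G$, we write $|G|$ for the
sum of its entries and $\operatorname{tr}G$ for the sum of its diagonal entries.

\begin{lma}\label{lem:graph}
Let $0<\gamma<1$. For all large $L$ there is a set $\cE\subseteq\{1,\dots,L\}^2$ such that
\[
 \Bigl|\sum_{(s,s'),(u,u')\in\cE}G_{s,u}G'_{s',u'}-\gamma^2|G||G'|
 -(\gamma-\gamma^2)\operatorname{tr}G\operatorname{tr}G'\Bigr|\le L^{7/4}
\]
for all $L\times L$ matrices $G,G'$ with nonnegative entries and all row and column sums at most one.
\end{lma}

\subsection{An invariant corner of fixed size}

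\begin{prop}\label{prop:main}
There is an absolute constant $c_0>0$ with the following property. For every separable
C*-subalgebra $S\subseteq A^\omega$, there is a contraction $v\in(A^\omega)^{\cC}\cap S'$ with
$v^2=0$ and
\[
 \tau\bigl(b(v^*v+vv^*)\bigr)\ge c_0\,\tau(b)
\]
for all $b\in S_+$ and all limit traces $\tau$.
\end{prop}
\begin{proof}
We begin with the absolute constants. In the universal C*-algebra generated by four positive
contractions $w_0,\dots,w_3$, set
\begin{equation}\label{eq:v}
 v=(2w_1-1)_+\,w_2\,(1-2w_1)_+,\qquad r_i=w_i-w_i^2,\qquad r=w_1+w_2+w_3-\tfrac32w_0.
\end{equation}
Then $v$ is a contraction and $v^2=0$. The quotient by $r,r_0,\dots,r_3$ is $M_2$, by the remarks
after \eqref{eq:trine}. There we have $v=q_1q_2(1-q_1)$ and $v^*v+vv^*=\frac3{16}q_0$. By
Lemma~\ref{lem:relations}, there is $C_0$ such that
\begin{equation}\label{eq:univ}
 \bigl\|v^*v+vv^*-\tfrac3{16}w_0\bigr\|_1\le\frac{\theta(P)}{200}
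 +C_0\Bigl(\|r\|_1+\sum_{i=0}^3\|r_i\|_1\Bigr)
\end{equation}
for any four positive contractions under a projection $P$ and any trace $\theta$. Fix $\kappa>0$
with $(1+27C_0)\sqrt\kappa\le1/25$, and set $c_0=\kappa/10$.

Now let $U\in\cC$ and $0<\varepsilon<1$. Choose $K$ admitting a $(K,U,\varepsilon)$-vector, and
let $N$ be as in Section~\ref{sec:small}. Set $M=N/\varepsilon$ and $\beta=\kappa/3$, and let $n$
and $\ell$ be given by Proposition~\ref{prop:pieces}. Let $k$ be a large prime. The implied
constants in $O(\cdot)$ and $o(\cdot)$, as $k\to\infty$, will depend only on $M$, $n$ and $\ell$.
Choose a set $\cE$ of pairs of labels by Lemma~\ref{lem:graph}, with $\gamma=\kappa/(4n^4\ell^2)$.
Then $\gamma L^2=\kappa(k/2)^2$. Applying the lemma to diagonal matrices gives
\begin{equation}\label{eq:sample}
 \sum_{(s,s')\in\cE}\alpha_s\alpha'_{s'}
 =\kappa\Bigl(\frac k2\,\E\alpha\Bigr)\Bigl(\frac k2\,\E\alpha'\Bigr)+o(1)
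\end{equation}
for all nonnegative functions $\alpha,\alpha'$ on the labels which are $O(1/k)$.

By Lemma~\ref{lem:reindex}, choose a datum of size $k$, with algebras $B_1$ and $C_1$, such that
$B_1$ commutes with $S$. Then choose a second one, with algebras $B_2$ and $C_2$, such that $B_2$
commutes with $S$, with $B_1$ and with the matrix entries of $C_1$ in a frame of $U$, and such
that $C_2$ commutes with $\lambda(B_1)$. In particular,
\begin{equation}\label{eq:commute}
 [B_1,B_2]=0,\qquad[C_1,\rho(B_2)]=0,\qquad[\lambda(B_1),C_2]=0.
\end{equation}
(In general $C_1$ and $C_2$ need not commute.) Denote the pieces of the two data by $y_{s,i}$ and
$y'_{s,i}$. For $i=0,1,2,3$, set
\[
 Y_i=\sum_{(s,s')\in\cE}y_{s,i}\,y'_{s',0}\qquad\text{and}\qquad w_i=\min\{Y_i,1\},
\]
and define $v\in A^\omega\cap A'\cap S'$ by \eqref{eq:v}.

We will use repeatedly that an extreme tracial state on a C*-algebra generated by two commuting
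unital subalgebras is the product of its restrictions. Indeed, the two subalgebras generate
commuting subfactors of a finite factor.

\medskip
\textbf{Claim 1:} \emph{If $k$ is large, then $\theta(v^*v+vv^*)\ge c_0$ for every product
$\theta=\theta_1\otimes\theta_2$ of tracial states on $C^*(B_1,B_2)$ with
$D(\theta_1),D(\theta_2)\le M$.}

By Proposition~\ref{prop:pieces}(a), the traces and ranks of all pieces are $O(1/k)$. So
\eqref{eq:avg} and \eqref{eq:sample} give $\theta(Y_0)=\kappa+o(1)$ and
$\theta(Y_i)\le\kappa+o(1)$. Let $p_i$ be the support of $Y_i$. Since ranks are subadditive, the
same estimates give
\[
 \theta(p_i)\le\sum_{(s,s')\in\cE}d_{\theta_1}(y_{s,i})\,d_{\theta_2}(y'_{s',0})
 \le\theta(Y_i)+\kappa(2\beta+\beta^2)+o(1)\le\theta(Y_i)+\kappa^2+o(1).
\]
Set $G_{s,u}=\theta_1(y_{s,i}y_{u,i})$ and $G'_{s,u}=\theta_2(y'_{s,0}y'_{u,0})$. These matrices
are symmetric with nonnegative entries. By \eqref{eq:avg}, we have $|G|,|G'|\le(2L/k)^2$, and
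their row sums are at most $(2L/k)(2M/k)=O(1/k)$. Lemma~\ref{lem:graph} therefore gives
\[
 \theta(Y_i^2)\le\gamma^2\Bigl(\frac{2L}k\Bigr)^4
 +\gamma\sum_s\theta_1(y_{s,i})\sum_s\theta_2(y'_{s,0})+o(1)=\kappa^2+\theta(Y_i)+o(1).
\]
It follows that $\|Y_i-p_i\|_2^2=\theta(Y_i^2)-2\theta(Y_i)+\theta(p_i)\le2\kappa^2+o(1)$. For
large $k$, we conclude that
\[
 \theta(p_i)\le2\kappa\qquad\text{and}\qquad\|Y_i-p_i\|_1\le3\kappa^{3/2}.
\]
By the last estimate in Proposition~\ref{prop:pieces}(a) and \eqref{eq:sample}, also
\[
 \bigl\|Y_1+Y_2+Y_3-\tfrac32Y_0\bigr\|_1\le\kappa\beta+o(1)\le\kappa^{3/2}.
\]
Both $Y_i-w_i$ and $r_i$ are positive and dominated by $|Y_i-p_i|$. Thus
$\|r_i\|_1\le3\kappa^{3/2}$, $\|r\|_1\le15\kappa^{3/2}$ and $\theta(w_0)\ge\kappa-4\kappa^{3/2}$.
Applying \eqref{eq:univ} with $P=p_0\vee\dots\vee p_3$, we obtain
\[
 \theta(v^*v+vv^*)\ge\frac{3\kappa}{16}-\frac\kappa{25}-(1+27C_0)\kappa^{3/2}\ge\frac\kappa{10},
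\]
which proves the claim.

\medskip
Let $b\in S$ be a positive contraction and let $\tau$ be a limit trace. On $C^*(B_1,B_2)$, the
functional $\tau(b\,\cdot)$ is a trace dominated by $\tau$. By Choquet's theorem it is an integral
of product tracial states, against a measure of mass $\tau(b)$. By \eqref{eq:bad}, Claim~1 applies
outside a set of measure at most $2N/M=2\varepsilon$. Hence
\begin{equation}\label{eq:size}
 \tau\bigl(b(v^*v+vv^*)\bigr)\ge c_0(\tau(b)-2\varepsilon).
\end{equation}

\medskip
\textbf{Claim 2:} \emph{If $k$ is large, then on $U^\omega$ we have, for every limit trace $\tau$
and every $i$,}
\[
 \Tr_\tau\bigl(\bigl|\lambda((1+Y_i)^{-1})-\rho((1+Y_i)^{-1})\bigr|\bigr)\le28\,r_U\,\varepsilon^{1/4}.
\]

Write $\lambda(Y_i)-\rho(Y_i)=\Delta_1+\Delta_2$, where
\[
 \Delta_1=\sum_{\cE}\bigl(\lambda(y_{s,i})-\rho(y_{s,i})\bigr)\rho(y'_{s',0}),\qquad
 \Delta_2=\sum_{\cE}\lambda(y_{s,i})\bigl(\lambda(y'_{s',0})-\rho(y'_{s',0})\bigr).
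\]
By \eqref{eq:commute}, the restriction of $\Tr_\tau$ to $C^*(C_1,\rho(B_2))$ is an integral of
products $\theta=\theta_1\otimes\theta_2$, against a measure of mass at most $r_U$. The functional
$\Tr_\tau\circ\lambda$ is a trace on $A^\omega$ of norm at most $r_U$. So by \eqref{eq:rho} and
\eqref{eq:bad}, outside a set of measure at most $3r_U\varepsilon$ the values of $D$ at
$\theta_1\circ\lambda$, $\theta_1\circ\rho$ and $\theta_2\circ\rho$ are all at most $M$. For such
$\theta$, Proposition~\ref{prop:pieces} and \eqref{eq:sample} give
\[
 \theta(|\Delta_1|)\le\sum_{\cE}\theta_1\bigl(|\lambda(y_{s,i})-\rho(y_{s,i})|\bigr)\,
 \theta_2(\rho(y'_{s',0}))\le\tfrac72\kappa\varepsilon^{1/4}+o(1)\le4\varepsilon^{1/4}.
\]
Setting $\delta=7r_U\varepsilon^{1/4}$, we get $\Tr_\tau(\min\{|\Delta_1|,1\})\le\delta$. The same
argument in $C^*(\lambda(B_1),C_2)$ gives $\Tr_\tau(\min\{|\Delta_2|,1\})\le\delta$.

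Now work in the von Neumann algebra of $\Tr_\tau$. Cut each $\Delta_j$ by the spectral projection
of $|\Delta_j|$ for $(1,\infty)$. This shows that $\Delta_1+\Delta_2$ is the sum of an element of
$1$-norm at most $2\delta$ and an element whose right support has trace at most $2\delta$. The
same is then true of
\[
 (1+\lambda(Y_i))^{-1}(\Delta_1+\Delta_2)(1+\rho(Y_i))^{-1}
 =\rho((1+Y_i)^{-1})-\lambda((1+Y_i)^{-1}).
\]
Since this element is a contraction, its $1$-norm is at most $4\delta$. The claim follows.

\medskip
By \eqref{eq:v}, the element $v$ is a norm limit of polynomials in the four positive contractions
$(1+Y_i)^{-1}$, and neither the polynomials nor the rate of convergence depend on our choices. So
Claim~2 implies that $\sup_\tau\Tr_\tau(|\lambda(v)-\rho(v)|^2)\to0$ as $\varepsilon\to0$, for
fixed $U$. We may take for $U$ the sum of any finite set of simple objects. Together with
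\eqref{eq:size}, the $\varepsilon$-test now produces the required element.
\end{proof}

\subsection{Unital matrix algebras}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Apply Proposition~\ref{prop:main} repeatedly to obtain $v_1,v_2,\ldots\in(A^\omega)^{\cC}$, taking
$S=C^*(1,v_1,\dots,v_{j-1})$ at step $j$. Set $h_j=v_j^*v_j+v_jv_j^*$. These are commuting
positive contractions, and for all $l$ and all limit traces $\tau$ we have
\[
 \tau\bigl((1-h_1)\cdots(1-h_l)\bigr)\le(1-c_0)^l.
\]
Since $v_j^2=0$, there is an order zero map $\varphi_j\colon M_2\to C^*(v_j)$ with
$\varphi_j(1)=h_j$. Order zero maps with commuting ranges can be merged: there is an order zero
map $\psi\colon M_2\to(A^\omega)^{\cC}$ with $\psi(1)=\frac1l(h_1+\dots+h_l)$. (See
\cite[Lemma 7.6]{KR}. For two maps, use a path of unital embeddings $M_2\to M_2\otimes M_2$ from
the first factor to the second, parametrized by $h_2/(h_1+h_2)$.)

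Where $\psi(1)<l^{-2}$, we have $\prod_j(1-h_j)\ge1-1/l$. Let $g(x)=\min\{1,l^2x\}$. For $l\ge2$,
the order zero map $g(\psi)$ of \cite{WZ} then satisfies $\tau(1-g(\psi)(1))\le2(1-c_0)^l$ for all
$\tau$. The $\varepsilon$-test gives a unital homomorphism $M_2\to(A^\omega)^{\cC}$. Reindexing
gives commuting copies of it, and hence unital copies of $M_{2^l}$ for all $l$. These contain
$M_d$ with a complement of trace less than $d/2^l$, so a final $\varepsilon$-test completes the
proof.
\end{proof}

\section{Property (SI), absorption, and applications}

In this section we return to the norm ultrapower. We assume until Section~\ref{sec:appl} that $A$
is separable, simple, unital, nuclear and $\JS$-stable. By \cite{Rordam}, either
$T(A)\ne\emptyset$ and $A$ has strict comparison, or $A$ is purely infinite.

\subsection{Equivariant property (SI)}

Call a pair $(e,f)$ of positive contractions in $A_\omega\cap A'$ \emph{admissible} if either $A$
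is purely infinite and $e=f=1$, or else $T(A)\ne\emptyset$, $e\in J$ and
$\inf_{j,\tau}\tau(f^j)>0$, where $\tau$ ranges over the limit traces. We first adapt the argument
of \cite{MS}, in the spirit of \cite{SzSI}. We need Izumi's extension of Kishimoto's theorem,
which we state for bimodules rather than for endomorphisms of the stabilization.

\begin{thm}[{\cite[Theorem 7.5]{Izumi}}]\label{thm:Izumi}
Let $Y$ be an irreducible bimodule of finite index over the simple C*-algebra $A$, with
$Y\not\cong A$. For every $\xi\in Y$ and every nonzero hereditary subalgebra $H\subseteq A$, one
has $\inf\{\|a\xi a\|\colon a\in H_+,\ \|a\|=1\}=0$.
\end{thm}

\begin{lma}\label{lem:si}
Suppose that the action of $\cC$ is outer, and let $(e,f)$ be admissible. Then there are
$s_1,s_2\in A_\omega\cap A'$ such that
\[
 s_i^*s_j=\delta_{ij}e,\qquad fs_i=s_i,\qquad s_i^*\xi s_j=0
\]
for all $i,j\in\{1,2\}$, all $Y\in\Irr(\cC)\setminus\{\mathbf 1\}$, and all $\xi\in Y$.
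\end{lma}
\begin{proof}
Fix a finite set $F\subseteq A$ containing $1$, a finite set $\Xi$ of vectors in nontrivial simple
objects, and a pure state $\psi$ of $A$. By \cite[Lemma 3.1]{MS}, there are finitely many
$c_p,d_p\in A$ such that $\sum_{p,p'}\psi(d_p^*ad_{p'})c_p^*c_{p'}$ is as close to $a$ as we wish,
for all $a\in F$.

Let $\delta>0$. By excision \cite{AAP}, there is a nonzero hereditary subalgebra $H\subseteq A$
such that
\[
 \|x^*(d_p^*ad_{p'}-\psi(d_p^*ad_{p'}))x'\|\le\delta
\]
for all contractions $x,x'\in H$, all $a\in F$ and all $p,p'$. We shrink $H$ finitely many times
using Theorem~\ref{thm:Izumi}, each time passing to the hereditary subalgebra generated by
$(a_0-\frac12)_+$, where $a_0$ is the element that the theorem provides. In this way we also
arrange that $\|x^*d_p^*\xi d_{p'}x'\|\le\delta$ for all $\xi\in\Xi$.

We claim that there are $r_1,r_2\in\overline{HA_\omega}$ with $r_i^*r_j=\delta_{ij}e$ and
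$fr_i=r_i$. This is clear if $A$ is purely infinite. Otherwise, since $H$ contains two orthogonal
nonzero positive contractions, it suffices to find one such element $r$ in $\overline{bA_\omega}$
for a given nonzero positive contraction $b\in A$. Applying the $\varepsilon$-test to the powers
of $f$ gives a positive contraction $g\in A_\omega\cap A'$ with $fg=g$ and $\inf_\tau\tau(g)>0$.
Writing $1=\sum_jx_j^*bx_j$, we see that $\tau(g)\le\|\sum_jx_jx_j^*\|\,\tau(bg)$. So there is
$\eta>0$ such that $z=(bg-\eta)_+$ has trace bounded below. Since $e\in J$, there are positive
representatives $(e_n)$ of $e$ with $\sup_{\tau\in T(A)}d_\tau(e_n)\to0$ along $\omega$. Strict
comparison, applied in each coordinate, gives $r_n$ with $\|r_n^*r_n-e_n\|\to0$ and with $r_nr_n^*$
in the hereditary subalgebra of $(b^{1/2}g_nb^{1/2}-\eta)_+$. Then $r=(r_n)$ satisfies $r^*r=e$ and
$r=\min\{1,bg/\eta\}\,r$. This proves the claim.

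Set $s_i=\sum_pd_pr_ic_p$. Then $fs_i=s_i$. If $\delta$ is small, then $s_i^*as_j$ is close to
$\delta_{ij}ae$ for $a\in F$, and $s_i^*\xi s_j$ is close to zero for $\xi\in\Xi$. By the
$\varepsilon$-test, we may assume that these relations hold exactly for all $a$ and $\xi$.
Expanding then gives $(as_i-s_ia)^*(as_i-s_ia)=0$, so each $s_i$ is central.
\end{proof}

Averaging $s_i$ with $\Phi$ would give an element of very small norm. We use the unbounded map
$\Omega$ on one side instead.

\begin{thm}\label{thm:si}
Suppose that the action of $\cC$ is outer and amenable. Let $(e,f)$ be an admissible pair in
$(A_\omega)^{\cC}$. Then there are $S_1,S_2\in(A_\omega)^{\cC}$ with $S_i^*S_j=\delta_{ij}e$ and
$fS_i=S_i$.
\end{thm}
\begin{proof}
Let $s_1,s_2$ be as in Lemma~\ref{lem:si}, and set $T_i=\Omega\circ m(s_i)$. We claim that
\begin{equation}\label{eq:isom}
 T_i^*T_j=\delta_{ij}\,m(e)\qquad\text{on }(\cH_K)_\omega\text{, for every finite }K.
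\end{equation}
For $X\in\Irr(\cC)$ and $\eta\in\bar X$, let $\eta^\sharp\in X$ be the vector satisfying
$R_X^*(\eta\otimes\xi)=\ip{\eta^\sharp}\xi$ for all $\xi\in X$. Let $Y\in\Irr(\cC)$,
$\eta'\in\bar Y$, $\xi\in X_\omega$ and $\xi'\in Y_\omega$. Then
\[
 \ip{T_i(\eta\otimes\xi)}{T_j(\eta'\otimes\xi')}
 =(d_Xd_Y)^{1/2}\ip{\xi}{\lambda(s_i^*)\,\Theta(\eta^\sharp\otimes\eta')\,\lambda(s_j)\xi'},
\]
where $\Theta\colon X\otimes\bar Y\to\cL(Y,X)$ is the bounded bimodule map given by
$\Theta(\chi\otimes\eta')=\chi\,R_Y^*(\eta'\otimes\cdot)$. Decompose $X\otimes\bar Y$ into simple
objects. By Lemma~\ref{lem:si}, only the trivial component of $\eta^\sharp\otimes\eta'$
contributes. It is zero if $X\ne Y$. If $X=Y$, it is
$d_X^{-1}\bar R_X\bar R_X^*(\eta^\sharp\otimes\eta')$, and the conjugate equations give
$\bar R_X^*(\eta^\sharp\otimes\eta')=\ip\eta{\eta'}$ and $\Theta(\bar R_X(a))=\lambda(a)$. So the
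inner product equals $\delta_{XY}\delta_{ij}\ip{\xi}{\ip\eta{\eta'}e\,\xi'}$, which
proves~\eqref{eq:isom}.

Let $U\in\cC$ and $\varepsilon>0$. By Lemma~\ref{lem:reindex}(a), whose proof does not involve
traces, there is a $(K,U,\varepsilon)$-vector $\zeta$ commuting with $e$. Set
$S_i=T_i\zeta\in A_\omega\cap A'$. Since $e$ and $f$ are invariant, \eqref{eq:invm} and
\eqref{eq:isom} give
\[
 S_i^*S_j=\delta_{ij}\ip\zeta{e\zeta}=\delta_{ij}e
 \qquad\text{and}\qquad fS_i=\Omega\bigl(m(fs_i)\zeta\bigr)=S_i.
\]
On $U_\omega$ we have $\lambda(S_i)=(T_i\otimes1_U)V$. Since $c_U$ intertwines the operators
$m(s_i)$, we get from \eqref{eq:Omega} that
\[
 \rho(S_i)=(1_U\otimes\Omega)\,m(s_i)(1_U\otimes\zeta)=(T_i\otimes1_U)W.
\]
By \eqref{eq:isom}, $T_i$ is contractive. Hence $\|\lambda(S_i)-\rho(S_i)\|\le\varepsilon$, and
the $\varepsilon$-test finishes the proof.
\end{proof}

\subsection{Absorption}

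\begin{lma}\label{lem:onto}
If $T(A)\ne\emptyset$ and the action is amenable, then the map
$(A_\omega)^{\cC}\to(A^\omega)^{\cC}$ is surjective.
\end{lma}
\begin{proof}
Lift a given contraction in $(A^\omega)^{\cC}$ to a contraction $x\in A_\omega\cap A'$, and let
$\zeta$ be a $(K,U,\varepsilon)$-vector commuting with $x$. By \eqref{eq:invm}, applied over
$A^\omega$, we have $\Phi(x)\equiv\ip\zeta{x\zeta}=x$ modulo $J$. By \eqref{eq:VW}, we have
$\|\lambda(\Phi(x))-\rho(\Phi(x))\|\le2\varepsilon$ on $U_\omega$. Now apply the $\varepsilon$-test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{thm:EGJ}, we need a unital homomorphism $\JS\to(A_\omega)^{\cC}$. By
Lemma~\ref{lem:amen}(b), we may assume that the action is outer and amenable.

If $A$ is purely infinite, Theorem~\ref{thm:si} gives two isometries with orthogonal ranges in
$(A_\omega)^{\cC}$. This algebra therefore contains $\mathcal O_\infty$, and hence $\JS$, unitally.

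Suppose that $T(A)\ne\emptyset$. By Theorem~\ref{thmB}, Lemma~\ref{lem:onto} and projectivity of
the cone over $M_2$, there is a contractive order zero map $\varphi\colon M_2\to(A_\omega)^{\cC}$
with $e=1-\varphi(1)\in J$. Set $f=\varphi(e_{11})$. Then $\tau(f^j)=1/2$ for all $j$ and all limit
traces $\tau$, so $(e,f)$ is admissible. Theorem~\ref{thm:si} gives an invariant $S_1$ with
$S_1^*S_1=1-\varphi(1)$ and $\varphi(e_{11})S_1=S_1$. By \cite[Proposition 5.1]{RW}, these
relations yield a unital homomorphism from the dimension drop algebra $Z_{2,3}$ to
$(A_\omega)^{\cC}$. Reindexing produces a sequence of such homomorphisms with commuting ranges.
Since $\JS$ embeds unitally into $Z_{2,3}^{\otimes\infty}$ by \cite{DT}, the proof is complete.
\end{proof}

\subsection{Inclusions and compact groups}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{corC}]
Let $\pi\colon X\to B$ be a bounded bimodule map, and let $(x_n)$ represent an element of
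$(A_\omega)^{\cC}$. Then $[x_n,\pi(\xi)]=\pi(x_n\xi-\xi x_n)\to0$ along $\omega$ for all
$\xi\in X$. So $(A_\omega)^{\cC}\subseteq A_\omega\cap B'$, and Theorems~\ref{thmA}
and~\ref{thm:EGJ} give a unital homomorphism $\JS\to A_\omega\cap B'$. By \cite{Sarkowicz}, this
is equivalent to the existence of the stated isomorphism. If $A\subseteq B_0\subseteq B$, the same
homomorphism takes values in $(B_0)_\omega\cap B_0'$, so $B_0$ is $\JS$-stable by
\cite[Theorem 2.2]{TW}. For the last assertion, take $X=B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
The algebra $A=B^\alpha$ is a full corner of $B\rtimes_\alpha G$. In particular, it is simple and
nuclear, and $\alpha$ is saturated. If $\alpha$ is cocycle conjugate to $\alpha\otimes\id_{\JS}$,
then the crossed product is $\JS$-stable, and so is its corner $A$.

Conversely, suppose that $A$ is $\JS$-stable. As $\alpha$ is saturated, the spectral bimodules
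$X_\pi=(B\otimes H_\pi)^G$ define an action on $A$ of the category of finite dimensional unitary
representations $(\pi,H_\pi)$ of $G$; see \cite{DCY,Nesh}. This category is amenable
\cite[Section 2.7]{NT}. The slice maps $X_\pi\to B$ are bounded bimodule maps, and their ranges
span a dense subspace by the Peter--Weyl theorem. As in the previous proof, we obtain a unital
homomorphism $\JS\to(B^\alpha)_\omega\cap B'$. The central sequence criterion for locally compact
groups \cite[Theorem 3.7]{SzSSA} shows that $\alpha$ is cocycle conjugate to
$\alpha\otimes\id_{\JS}$.
\end{proof}

\appendix
\section{A random bipartite graph}\label{app}

The only probabilistic result we need is the bounded differences inequality \cite{McD}. Let $Q$ be
a function of $j$ independent random variables, and suppose that altering any one of them changes
$Q$ by at most $c$. Then $Q$ differs from its expectation by more than $u$ with probability at
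most $2\exp(-2u^2/(jc^2))$.

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
A \emph{partial permutation matrix} has entries in $\{0,1\}$, with at most one nonzero entry in
each row and each column. There are at most $(L+1)^L$ of them. By Birkhoff's theorem, their convex
hull contains every matrix allowed in the lemma. The expression to be bounded is bilinear in
$(G,G')$, so it suffices to treat partial permutation matrices.

Put each pair $(s,s')$ into $\cE$ independently with probability $\gamma$, and let $\chi_{s,s'}$
be the indicator of this event. For fixed partial permutation matrices $G$ and $G'$, set
\[
 Q=\sum_{s,s',u,u'}\chi_{s,s'}\,\chi_{u,u'}\,G_{s,u}\,G'_{s',u'}.
\]
The product $\chi_{s,s'}\chi_{u,u'}$ has expectation $\gamma$ if $(s,s')=(u,u')$, and $\gamma^2$
otherwise. So the expectation of $Q$ is
$\gamma^2|G||G'|+(\gamma-\gamma^2)\operatorname{tr}G\operatorname{tr}G'$. Each of the $L^2$
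indicators occurs in at most two terms with nonzero coefficient. Therefore $Q$ differs from its
expectation by more than $L^{7/4}$ with probability at most $2\exp(-L^{3/2}/2)$. For large $L$ we
have
\[
 2(L+1)^{2L}\exp(-L^{3/2}/2)<1,
\]
so some choice of $\cE$ works for all $G$ and $G'$ simultaneously.
\end{proof}

\end{document}
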